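# Polynomial rings are Noetherian up to symmetry exactly when orbit growth is at most exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group $G$ act on an infinite set $S$, and let $k$ be a nonzero commutative Noetherian ring. We prove that $k[S]$ is Noetherian up to the action of $G$ if and only if the number of orbits on $n$-element subsets of $S$ grows at most exponentially. In that case every finitely generated discrete $k[S]G$-module is Noetherian. The proof also establishes the Braunfeld–Laskowski conjecture: for homogeneous $\omega$-categorical structures, monadic NIP, at most exponential growth, and well-quasi-ordering of the age are equivalent.

## 1. Introduction

The ring $k[S]=k[x_s:s\in S]$ is *$G$-Noetherian* if its $G$-stable ideals satisfy the ascending chain condition. A module over the skew group ring $k[S]G$ is *discrete* if each of its elements is fixed by the pointwise stabilizer of some finite subset of $S$.

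Let $\pi_G(n)$ be the number of orbits on $n$-element subsets. The action is *oligomorphic* if all $\pi_G(n)$ are finite. The *canonical structure* on $S$ has one relation for each orbit on tuples. It is *monadically NIP* if all expansions of models of its theory by unary predicates are NIP. We abbreviate well-quasi-order to wqo.

### Previous results

Cohen [Co] proved that $k[S]$ is $\mathrm{Sym}(S)$-Noetherian; see also [AH, HS], and [NR] for modules. Li, Peng and Yuan [LPY] proved Noetherianity for highly homogeneous actions, which is the case $\pi_G\equiv1$. They treated modules when the action is also highly transitive or order-preserving. They asked for a combinatorial condition equivalent to $G$-Noetherianity.

The strongest general criteria I know are due to Laudone–Snowden [LS] and Ghosh–Lasota [GL]. It is necessary that monomials be wqo under divisibility up to symmetry. It is sufficient that this remain true after adding compatible linear orders. Ghosh and Lasota observed that a conjecture of Pouzet would close this gap.

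Braunfeld and Laskowski [BL, Conjecture 1], extending a question of Macpherson [Ma, Question 2.2.7], conjectured the equivalence of conditions (3), (4) and (6) below for oligomorphic actions. They proved (3)⇒(6). Their claimed weak form of (4)⇒(6) was withdrawn in the corrigenda. The equivalence of (3) and (6) is still listed as a conjecture in [BG].

For hereditary classes of *graphs*, Dumas–Lopez [DL] and Duron–Mählmann–Toruńczyk [DMT] recently showed that wqo *with two labels* implies monadic NIP, at most exponential growth, and wqo with labels from any wqo.

### The new result

**Theorem.** The following are equivalent.

1. $k[S]$ is $G$-Noetherian.
2. Every finitely generated discrete $k[S]G$-module is Noetherian.
3. There is a constant $\gamma$ with $\pi_G(n)\le\gamma^n$ for all $n$.
4. The finite subsets of $S$ contain no infinite antichain for the relation "$gA\subseteq B$ for some $g\in G$".
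5. One can linearly order each finite subset of $S$ so that the following holds. For every wqo $\Lambda$ and every infinite sequence of labelled finite subsets $\lambda_i:A_i\to\Lambda$, there are $i<j$ and $g\in G$ that maps $A_i$ increasingly into $A_j$ with $\lambda_i(a)\le\lambda_j(ga)$ for all $a\in A_i$.
6. The action is oligomorphic and its canonical structure is monadically NIP.

If these conditions hold, there is $\ell$ such that the orbit of any tuple is determined by the orbits of its subtuples of length at most $\ell$. If they fail for an oligomorphic action, then $\pi_G(n)\ge n^{(1-o(1))n}$.

This answers the question of [LPY], removes the ordering hypothesis of [LS, GL] for all group actions, and proves the Braunfeld–Laskowski conjecture. It also shows that $G$-Noetherianity is independent of $k$ and can be tested on squarefree monomial ideals.

Section 2 proves (5)⇒(2)⇒(1)⇒(4). Sections 3–6 show that (6) implies (3), (5) and the existence of $\ell$. Section 7 shows that (3) and (4) each imply (6).

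Locating elements along an indiscernible sequence is an idea from [Sh, BL]; see [Ch] for related results on forking. Section 5 generalizes modular decomposition. Section 6 uses minimal bad sequences [NW] in a nested form similar to [RS]. Path-like obstructions, as in Section 7, are used for graphs in [DMT].

## 2. Preliminaries

### The algebraic implications

The implication (2)⇒(1) is trivial. For (1)⇒(4), note that an infinite antichain $(A_i)$ gives a strictly increasing chain of ideals, the $n$th generated by the orbits of $\prod_{a\in A_i}x_a$ for $i\le n$.

*Proof of (5)⇒(2).* This is the usual Gröbner argument, as in [LS, GL]. Let $F_d$ be the free $k[S]$-module with basis $(e_{\bar t})_{\bar t\in S^d}$. Every finitely generated discrete module is a quotient of a finite sum of such modules. Suppose that $M_1\subsetneq M_2\subsetneq\cdots$ are $k[S]G$-submodules of $F_d$.

For finite $A$, let $F_d(A)$ be the $k$-span of the monomials $x^\alpha e_{\bar t}$ involving only elements of $A$. Using the order on $A$, well-order these monomials lexicographically, first by $\bar t$ and then by $\alpha$. Increasing injections and multiplication by monomials preserve this order.

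Choose $A_n$ such that $F_d(A_n)$ meets $M_{n+1}\setminus M_n$. In this intersection choose $f_n$ with least leading monomial $x^\alpha e_{\bar t}$. Label $a\in A_n$ by $(\alpha(a),\{j:t_j=a\})$, comparing second coordinates by equality.

By (5) and Ramsey's theorem, there is an infinite subsequence in which each labelled set embeds in all later ones. Since $k$ is Noetherian, the leading coefficient of some $f_n$ in this subsequence is a $k$-linear combination of earlier ones. We can therefore cancel its leading term within $F_d(A_n)$, using multiples of translates of earlier $f_j$. These lie in $M_n$, contradicting the choice of $f_n$. ∎

### Model theory

Each of (3), (4) and (6) implies that the action is oligomorphic, so we assume this from now on. Let $T$ be the theory of the canonical structure. It has finitely many $n$-types for each $n$, and they correspond to the orbits on $S^n$.

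We work in a sufficiently saturated and homogeneous model $\mathfrak M$ of $T$. An *element* is a single element of $\mathfrak M$, and tuples are finite. Write $\bar a\equiv_C\bar b$ for equality of types over $C$. Write $\bar a\equiv^s_C\bar b$ for equality of types over $\overline C=\operatorname{acl}^{\rm eq}(C)$.

A sequence indiscernible over a set $B$ is indiscernible over $\overline B$. For finite $C$ we use two further standard facts.

- The number of $\equiv_C^s$-classes of $n$-tuples is bounded in terms of $n$ and $|C|$. Whether $\bar a\equiv^s_C\bar b$ holds depends only on $\operatorname{tp}(\bar a\bar bC)$.
- The relation $\equiv_C^s$ is the transitive closure of "lying on a common $C$-indiscernible sequence indexed by $\mathbb Q$". Indeed, this closure is $C$-definable by $\omega$-categoricity, and has finitely many classes by Ramsey's theorem and compactness.

Beyond textbook facts [Si], we need only the following result.

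**Fact 2.1** ([BL, Theorem 1.1 and Proposition 3.11], with the corrigenda). If $T$ is monadically NIP, then it is NIP and satisfies:

- **(DP)** If two infinite sequences of tuples are each indiscernible over the other, and $x$ is an element, then one of them is indiscernible over $x$.
- **(Tr)** If an indiscernible sequence without endpoints is indiscernible over each element of $B$, then it is indiscernible over $B$.

If $T$ is not monadically NIP, there are an indiscernible sequence $(\bar d_s)_{s\in\mathbb Q}$, a formula $\varphi$, and elements $c(s,t)$ for $s<t$, such that whenever $s'<s<t<t'$,
$$
\varphi(\bar d_s,\bar d_t,c(s,t)),\qquad
\neg\varphi(\bar d_{s'},\bar d_t,c(s,t)),\qquad
\neg\varphi(\bar d_s,\bar d_{t'},c(s,t)).
$$

## 3. Separation along indiscernible sequences

In Sections 3–6, $T$ is monadically NIP.

A *line* is an indiscernible sequence $I=(a_t)_{t\in\mathbb R}$ of distinct elements. It is *symmetric* if it is an indiscernible set. By NIP, a symmetric line has a global average type $p$, consisting of the formulas satisfied by all but finitely many terms.

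Write $I_U=(a_t)_{t\in U}$. An element $x$ *cuts $I$ at $t$* if there is no open interval $U\ni t$ such that $I_U$ is indiscernible over $x$. In particular, $a_t$ cuts at $t$.

**Lemma 3.1.**

(a) An element has at most one cut point.

(b) If no element of $B$ cuts in the open interval $U$, then $I_U$ is indiscernible over $B$.

(c) Let $I$ be symmetric. The terms at which no element of $B$ cuts realize $p|B$ and form an indiscernible set over $B$. Moreover, $x$ cuts at $t$ if and only if no infinite subset of $I$ containing $a_t$ is an indiscernible set over $x$. Thus the term at which $x$ cuts does not depend on the ordering of $I$.

*Proof.* Disjoint intervals of $I$ are mutually indiscernible, so (DP) gives (a).

For (b), assume $B$ is finite and take an increasing tuple from $I_U$. By (Tr), a small interval around any one entry is indiscernible over $B$ and the other entries. The type of the tuple over $B$ is therefore locally constant in that entry's index. So it is constant as the index moves between its neighbours within $U$. Such moves connect any two increasing tuples of the same length.

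For (c), again assume $B$ is finite. If no element of $B$ cuts at $s$, then (b) gives $a_s\models p|B$. Apply this with the other entries of a tuple added to $B$. It lets us replace entries one at a time, proving the first assertion and the "if" direction.

Conversely, suppose $x$ cuts at $t$. Then $I\setminus\{a_t\}$ is an indiscernible set over $xa_t$. So any infinite subset containing $a_t$ realizes all types over $x$ of tuples from $I$. It cannot be an indiscernible set over $x$. ∎

**Lemma 3.2.** Let $J$ be a line and $K$ an indiscernible sequence of tuples without endpoints. Suppose $J$ is indiscernible over $K$, and $K$ is indiscernible over one term of $J$. Then $K$ is indiscernible over every element that cuts $J$.

*Proof.* All terms of $J$ have the same type over $K$. Thus $K$ is indiscernible over each of them, and over $J$ by (Tr). Apply (DP). ∎

If $I$ is not symmetric, some adjacent transposition changes the type of an increasing tuple. So there are $m$ and a formula $\psi$ with the following property. For increasing $m$-tuples $\bar z<\bar w$ from $I$, write $u\prec v$ for $\psi(\bar z,u,v,\bar w)$. Then distinct terms between $\bar z$ and $\bar w$ satisfy $a_s\prec a_t$ exactly when $s<t$. For such $s<t$ and any element $e$, Lemma 3.1 gives
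$$
a_s\prec e\ \text{ and }\ \neg(a_t\prec e)
\quad\Longrightarrow\quad e\text{ cuts }I\text{ in }[s,t].\tag{3.1}
$$

**Lemma 3.3.** In this situation let $s_1<s_2<s_3<s_4$ lie between the indices of $\bar z$ and $\bar w$. If
$$a_{s_1}a_{s_2}a_{s_3}\equiv_{y\bar z\bar w}a_{s_2}a_{s_3}a_{s_4},$$
then $y$ does not cut in $V=(s_2,s_3)$.

*Proof.* Let $h$ be an automorphism fixing $y\bar z\bar w$ and sending the first triple to the second. By (3.1), the terms of $hI_V$ cut $I$ in $[s_3,s_4]$, and those of $h^{-1}I_V$ cut in $[s_1,s_2]$. Hence $I_V$ is indiscernible over both $hI_V$ and $h^{-1}I_V$. So $I_V$ and $hI_V$ are mutually indiscernible. If $y$ cut in $V$, neither would be indiscernible over $y$, contrary to (DP). ∎

**Lemma 3.4.** If $I$ is symmetric, every automorphism $h$ fixing three terms of $I$ fixes its average type $p$.

*Proof.* Suppose $p|B\ne(hp)|B$ with $B$ finite. Choose a countably infinite $J\subseteq hI$, avoiding the three terms, whose elements realize $(hp)|B$. By passing to an infinite subset, we may assume that two of the three terms are not cut points in $I$ of any element of $J$.

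Choose distinct $a,a'\in I$ at which no element of $B\cup J$ cuts. They have the same type over $J$ as those two terms. So $J\cup\{a,a'\}$ is an indiscernible set; extend it to a symmetric line $L$.

Since $a\models p|B$ while all of $J$ realizes $(hp)|B$, some $y\in B$ cuts $L$ at $a$. Then $J\cup\{a'\}$ is an indiscernible set over $y$, but $J\cup\{a\}$ is not. This contradicts $a\equiv_{BJ}a'$. ∎

The next two propositions control the two sides of an interval using boundedly many parameters.

**Proposition 3.5.** For each line $I$ there is $r=r(I)$ with the following property. Let $U$ be an open interval, $C$ a finite set containing $r$ terms of $I_U$, and $X$ a finite set of elements cutting in $U$. If no entry of $\bar y\bar y'$ cuts in $U$, then
$$\bar y\equiv_C^s\bar y'\quad\Longrightarrow\quad\bar y\equiv^s_{C\cup X}\bar y'.$$

*Proof.* Take $r=3$ if $I$ is symmetric, and $r=2m+5$ otherwise. Let $B$ consist of the elements of $C$ not cutting in $U$, and add $C\setminus B$ to $X$.

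Since $I_U$ is indiscernible over $B\bar y\bar y'$, we have $\bar y\equiv^s_{B\bar c}\bar y'$ for *every* increasing $r$-tuple $\bar c$ from $I_U$. So $\bar y$ and $\bar y'$ are linked by a finite chain of $B\bar c$-indiscernible sequences $K_i$ indexed by $\mathbb Q$. It suffices to choose $\bar c$ and the chain so that each $K_i$ is indiscernible over each $x\in X$. Then (Tr) makes the $K_i$ indiscernible over $B\cup X$.

Suppose $I$ is not symmetric. Take
$$\bar c=(\bar z,a_{s_1},a_{s_2},a_*,a_{s_3},a_{s_4},\bar w),$$
with all cut points of $X$ in $V=(s_2,s_3)$. Every element occurring in $K_i$ has the type over $\bar c$ of an entry of $\bar y$. By Lemma 3.3 it does not cut in $V$. Hence $I_V$ is indiscernible over $K_i$, while $K_i$ is indiscernible over $a_*\in I_V$. Apply Lemma 3.2.

Suppose $I$ is symmetric. Choose $\bar c$ avoiding the cut points of $X$. The elements in the chain have only countably many cut points. By Lemma 3.1(c), we can move the chain by an automorphism that fixes $B\bar c\bar y\bar y'$ and $I\setminus I_U$ and permutes $I_U$, so that these cut points avoid those of $X$.

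Delete from $I$ the terms at which elements of the chain cut, and reindex the rest as a line $J$. It is indiscernible over $K_i$, and its terms realize $p|K_i$. Since $p$ is $\bar c$-invariant by Lemma 3.4, $K_i$ is indiscernible over any one term of $J$. Every $x\in X$ cuts $J$, so Lemma 3.2 applies. ∎

**Proposition 3.6.** Let $U$ be a bounded open interval. Let $\bar c^-$ and $\bar c^+$ be increasing $r(I)$-tuples from $I$, with indices below $\inf U$ and above $\sup U$ respectively. Suppose all entries of $\bar x\bar x'$ cut in $U$, and no entry of $\bar y$ does. Then
$$\bar x\bar c^+\equiv^s_{\bar c^-}\bar x'\bar c^+
\quad\Longrightarrow\quad\bar x\equiv_{\bar y}\bar x'.$$

*Proof.* Put $C=\bar c^-\bar c^+$. We first show $\bar x\equiv^s_C\bar x'$. Choose an automorphism $\sigma$ that fixes $\overline C$, maps $I$ increasingly onto itself, and moves the cut points of $\bar x\bar x'$ above $\sup U$. Proposition 3.5, for the interval $(-\infty,\sup U)$, gives
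$$\sigma(\bar x)\bar c^+\equiv_{\bar c^-\bar x}\sigma(\bar x')\bar c^+.$$
Since $\sigma\bar x\equiv_C^s\bar x$, it follows that $\bar x\equiv_C^s\sigma\bar x'\equiv_C^s\bar x'$.

Now suppose $\theta(\bar x,\bar y)\wedge\neg\theta(\bar x',\bar y)$. For any $n$, choose automorphisms $\sigma_1,\dots,\sigma_n$ that fix $\bar y$ and $I\setminus I_U$, permute $I_U$ increasingly, and move the cut points of $\bar x\bar x'$ into successive disjoint intervals. Put $\bar x_j^0=\sigma_j\bar x$ and $\bar x_j^1=\sigma_j\bar x'$.

We have $\bar x_j^0\equiv_C^s\bar x_j^1$. Apply Proposition 3.5 first to the half-line left of the $j$th interval, and then to the half-line right of it. This shows that $\bar x_j^0$ and $\bar x_j^1$ have the same type over all the $\bar x_i^\varepsilon$ with $i\ne j$.

So all $2^n$ tuples $\bar x_1^{\varepsilon_1}\cdots\bar x_n^{\varepsilon_n}$ have the same type. But $\theta(\bar x_j^\varepsilon,\bar y)$ holds exactly when $\varepsilon=0$. Hence $\theta$ shatters $\{\bar x_1^0,\dots,\bar x_n^0\}$. As $n$ is arbitrary, this contradicts NIP. ∎

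**Lemma 3.7.** There is $N$ such that every sequence of $N$ distinct elements has a subsequence that is an increasing $(4r(I)+3)$-tuple from some line $I$.

*Proof.* Being such a tuple depends only on its type, and all types are isolated. If there were no $N$, compactness would give an infinite sequence of distinct elements with no such subsequence. Extract a line from it by Ramsey's theorem and compactness. Every increasing tuple of this line has the type of a subsequence, a contradiction. ∎

Fix this $N$ through Section 6.

## 4. Bounded arity

**Lemma 4.1.** Let $C$ and $E\subseteq A$ be finite sets, and let $D\supseteq C$ be a set of possibly imaginary parameters. For each $m$ there is $m'$, depending only on $m$ and $|C\cup E|$, with the following property. Suppose $f:A\to\mathfrak M$ is elementary over $D$ on all subsets of size at most $m'$. Then for some automorphism $h$ fixing $D$, the map $hf$ fixes $E$ and is elementary over $\overline{C\cup E}$ on all subsets of size at most $m$.

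*Proof.* Choose $A_0\subseteq A$ of bounded size containing $E$ and a representative of each $\equiv^s_{C\cup E}$-class of $m$-tuples from $A$. Take $m'\ge|A_0|+m$, and choose $h$ so that $hf$ fixes $A_0$. If $\bar x$ has representative $\bar x_0$, then $hf\bar x\equiv_{CA_0}\bar x$. Thus $hf\bar x\equiv^s_{C\cup E}\bar x_0\equiv^s_{C\cup E}\bar x$. ∎

**Proposition 4.2.** There is $\ell\ge2$ such that a map on a finite set is elementary whenever its restrictions to subsets of size at most $\ell$ are elementary.

*Proof.* Call a finite set $A$ *$C$-critical* if some map $f:A\to\mathfrak M$ is elementary over $\overline C$ on every proper subset, but not on $A$. By Lemma 4.1 with $C=D=E=\varnothing$, it suffices to bound the size of $\varnothing$-critical sets. Suppose there is no bound.

Let $A$ be $C$-critical and large in terms of $m$ and $|C|$, and let $b\in A$. Apply Lemma 4.1 with $D=\overline C$ and $E=\{b\}$. The map $hf$ is not elementary over $\overline{Cb}$ on $A\setminus\{b\}$. A minimal subset on which this fails is $Cb$-critical and has more than $m$ elements.

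Iterating, we obtain $A_0\supseteq\cdots\supseteq A_{N-1}$ and distinct $b_i\in A_i$, with $A_i$ critical over $\{b_j:j<i\}$. Apply Lemma 3.7 to $(b_i)$, obtaining a line $I$ and a subsequence of $4r+3$ terms. Let $b_i$ be the $(r+2)$nd of these terms, and put $C=\{b_j:j<i\}$ and $A=A_i$. Then $C$ contains the first $r+1$ terms and $A$ contains the others.

Let $u$ be a middle term of the last $3r$ terms. We may assume that the map $f$ witnessing criticality fixes $A\setminus\{u\}$. Put $u'=f(u)$. We find an open interval $U$ such that $I_U$ contains $r$ elements of $C$ and an element of $A$, and neither $u$ nor $u'$ cuts in $U$.

- If $I$ is not symmetric, note that $u'\equiv_{A\setminus\{u,b_i\}}u$. By (3.1), $u'$ cuts in the closed interval between the two neighbours of $u$ in the subsequence. Take $U$ to contain just the first $r+3$ terms of the subsequence.
- If $I$ is symmetric, $u'$ cuts at no more than one of the first $r+3$ terms. Reorder $I$ so that the others lie in an interval avoiding the cut points of $u$ and $u'$.

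Let $X\ne\varnothing$ be the set of elements of $A$ cutting in $U$, and let $\bar y$ enumerate $A\setminus X$. Criticality gives $\bar y\equiv_C^s f\bar y$. Proposition 3.5 then gives $\bar y\equiv^s_{C\cup X}f\bar y$. Since $f$ fixes $X$, it is elementary over $\overline C$, a contradiction. ∎

Fix this $\ell$. It follows that equality of types over any parameter set can be checked on subtuples of length at most $\ell$.

## 5. Decomposing finite sets

Fix a nonempty finite $A\subseteq S$. For $C\subseteq A$, call $X\subseteq A$ a *$C$-clan* if all tuples $\bar x,\bar x'$ from $X$ satisfy
$$\bar x\equiv_C\bar x'\quad\Longrightarrow\quad
\bar x\equiv_{C\cup(A\setminus X)}\bar x'.$$
A *$C$-block* is a nonempty $C$-clan that is not the disjoint union of two nonempty $C$-clans. Singletons are blocks, and $A$ is a clan.

**Lemma 5.1.** Let $C\subseteq C'\subseteq A$, and let $X$ be a $C$-clan.

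(a) $X$ is a $C'$-clan.

(b) If $X$ is disjoint from $C'\setminus C$ and $P$ is a $C'$-clan, then $X\cap P$ is a $C$-clan.

(c) If every type over $C$ of an $\ell$-tuple from $X$ is realized in $X\cap C'$, then $A\setminus X$ is a $C'$-clan.

(d) Suppose $X$ is a $C$-block disjoint from $C'\setminus C$. If $X$ lies in the union of two disjoint $C'$-clans, then it lies in one of them. In particular, $X$ is a $C'$-block.

*Proof.* For (a), append $C'\cap X$ to both tuples and use the definition.

For (b), let $\bar x\equiv_C\bar x'$ be tuples from $X\cap P$. They have the same type over $C\cup(A\setminus X)$, which contains $C'\cup(P\setminus X)$. Append $P\setminus X$ to both and use that $P$ is a $C'$-clan.

For (c), take $\bar y\equiv_{C'}\bar y'$ from $A\setminus X$, and append $C'\setminus X$ to both. Given an $\ell$-tuple $\bar x$ from $X$, choose $\bar x_0\equiv_C\bar x$ in $X\cap C'$. Then
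$$\bar x\bar y\equiv\bar x_0\bar y\equiv\bar x_0\bar y'\equiv\bar x\bar y'.$$
Proposition 4.2 gives $\bar y\equiv_X\bar y'$, as required.

Part (d) follows from (a) and (b). ∎

We now build a rooted tree. A node of *level* $i\ge0$ carries a set $Y$, parameter sets $\varnothing=C_0\subseteq\cdots\subseteq C_i$, and data $(Y_j,\mathcal P_j,b_j)$ for $0\le j<i$, where $\mathcal P_j$ is a partition of $Y_j$. Let $\mathcal P_{-1}$ be the partition of $A$ into singletons. We maintain the following invariant:

> $Y$ is a nonempty $C_i$-clan disjoint from $C_i$. It is a union of members of $\mathcal P_{i-1}$, each of which is a $C_i$-block.

The root has level $0$ and set $A$. Children inherit the data appropriate to their level and are defined by three rules.

**Rule 1: $Y\in\mathcal P_{i-1}$.** If $i=0$, the node is a leaf. Otherwise it has one child, with set $Y$ and level $i-1$.

**Rule 2: $Y$ is not a $C_i$-block.** Split $Y$ into two nonempty $C_i$-clans. These are the children, both of level $i$.

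**Rule 3: otherwise.** Put $Y_i=Y$. Choose a partition $\mathcal P_i$ of $Y_i$ into at least two $C_i$-blocks, each a union of members of $\mathcal P_{i-1}$, **with as few parts as possible**. Such partitions exist by the invariant. Choose $b_i\in Y_i$ and a set $C_{i+1}\subseteq A$ containing $C_i\cup\{b_i\}$ such that:

- (α) every $(\ell+N)$-tuple from $A$ is $\equiv^s_{C_i}$ to one from $C_{i+1}$;
- (β) if $X\in\mathcal P_i$ meets $C_{i+1}$, every $\ell$-tuple from $X$ is $\equiv_{C_i}$ to one from $X\cap C_{i+1}$.

By satisfying (α) first and then (β), we keep $|C_{i+1}|$ bounded in terms of $|C_i|$. Each member of $\mathcal P_i$ meeting $C_{i+1}$ is a child of level $i$. The union of the other members, if nonempty, is a child of level $i+1$.

Lemma 5.1 shows that the invariant is preserved. The tree is finite, because a child has either a smaller set, or the same set and a smaller level.

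**Proposition 5.2.** Every node has level less than $N$.

*Proof.* A node of level $N$ carries sets $Y_0\supseteq\cdots\supseteq Y_{N-1}$ and distinct elements $b_0,\dots,b_{N-1}$. By Lemma 3.7, these elements have a subsequence
$$\bar c^-,\ \bar c^0,\ b_j,\ b_i,\ \bar c^+,\ b_n,\ \bar c^{++}$$
that is increasing in a line $I$, where each barred tuple has length $r(I)\le N$. Thus $j<i<n$, and
$$\bar c^-\bar c^0\subseteq C_j,\qquad\bar c^+\subseteq C_n,\qquad\bar c^{++}\subseteq Y_n.$$

Take an open interval $U$ containing the indices of $\bar c^0,b_j,b_i$, whose closure contains no other index of the subsequence. Let $P$ be the set of elements of $A$ cutting in $U$, and let $Q=A\setminus P$. By (α), tuples from $A$ of length at most $\ell+N$ satisfy
$$\bar x\equiv_{C_i}\bar x'\quad\Longrightarrow\quad\bar x\equiv^s_{C_j}\bar x'.\tag{5.1}$$

*The set $Q$ is a $C_i$-clan.* Take two tuples from $Q$ of the same type over $C_i$, and append $C_i\cap Q$ to both. By (5.1) and Proposition 3.5, corresponding subtuples of length at most $\ell$ have the same type over $P$. Hence so do the whole tuples.

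*The set $P$ is a clan over $C'=C_i\cup\bar c$, for both $\bar c=\bar c^+$ and $\bar c=\bar c^{++}$.* Take two tuples from $P$ of the same type over $C'$, and append $C'\cap P$. By (5.1), corresponding subtuples $\bar x,\bar x'$ of length at most $\ell$ satisfy $\bar x\bar c\equiv^s_{\bar c^-}\bar x'\bar c$. By Proposition 3.6 they have the same type over $Q$. Hence so do the whole tuples.

In particular $P$ and $Q$ are $C_n$-clans. The $C_n$-block $Y_n$ contains $b_n\in Q$, so $Y_n\subseteq Q$.

The set $Y_n$ is a union of at least two members of $\mathcal P_i$. Every other member of $\mathcal P_i$ avoids $\bar c^{++}$, so it lies in $P$ or in $Q$ by Lemma 5.1(d). Thus $Y_i\cap Q$ is a $C_i$-clan and a union of members of $\mathcal P_i$. It omits $b_i$.

Split this clan repeatedly until it is partitioned into $C_i$-blocks. By Lemma 5.1(a),(d), no step divides $Y_n$ or a member of $\mathcal P_i$. The resulting block containing $Y_n$ is therefore a union of at least two, but not all, members of $\mathcal P_i$. Merging these members contradicts the minimality in Rule 3. ∎

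Consequently, the sizes of all parameter sets and the number of children of a node are bounded independently of $A$.

## 6. Proof that (6) implies (3) and (5)

For each nonempty finite $A\subseteq S$, fix a tree as above. Order the children of each node, and order $A$ by reading the leaves from left to right. Enumerate each parameter set when it is created.

For a node $v$ of level $i$, write $X_v$ for its set and $\bar c_v$ for the enumeration of $C_i$. An *embedding* $v\to w$, between nodes of possibly different trees, is an increasing map $g:X_v\to X_w$ such that $\bar c_v\bar x\equiv\bar c_w\,g\bar x$ for all tuples $\bar x$ from $X_v$.

The *signature* of a leaf is the type of its element. The signature of a node $v$ with children $v_1,\dots,v_m$ records the levels and parameter lengths of these $m+1$ nodes, together with the set
$$\{\operatorname{tp}(\bar c_v,\bar c_{v_1},\dots,\bar c_{v_m},\bar x_1,\dots,\bar x_m):\bar x_s\in X_{v_s}^{\ell}\}.$$
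There are only finitely many signatures.

**Lemma 6.1.** If non-leaves $v,w$ have the same signature and $g_s:v_s\to w_s$ are embeddings, then $\bigcup_sg_s$ is an embedding $v\to w$.

*Proof.* The union is increasing. Given $\bar x_s\in X_{v_s}^\ell$, choose $\bar y_s\in X_{w_s}^\ell$ giving the same member of the displayed set. Then $\bar y_s\equiv_{\bar c_{w_s}}g_s\bar x_s$.

The set $X_{w_s}$ is a $\bar c_{w_s}$-clan, disjoint from $\bar c_w$ and from the sets of its siblings. So we may replace the $\bar y_s$ by the $g_s\bar x_s$ one at a time, without changing their joint type over $\bar c_w$. Proposition 4.2 finishes the proof. ∎

*Proof of (3).* A tree with $n$ leaves has at most $2Nn$ nodes, because only Rule 1 gives a single child and it lowers the level. There are at most exponentially many ordered trees of this size labelled by signatures. By Lemma 6.1 and induction, the labelled tree determines the orbit of $A$. ∎

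*Proof of (5).* Consider the nodes of the trees of a sequence of $\Lambda$-labelled sets, which we may assume nonempty. Write $v\preceq w$ if some embedding $v\to w$ does not decrease labels.

For $v$ of level $i$, let $R(v)$ consist of $v$ and its level-$i$ descendants reached through nodes of level at least $i$. Every $w\in R(v)$ has $\bar c_w=\bar c_v$, so inclusion gives $w\preceq v$. An *exit* of $v$ is a level-$(i-1)$ child of a member of $R(v)$.

**Claim.** A set $\mathcal V$ of level-$i$ nodes is wqo if the set of all their exits is wqo.

We use downward induction on $i$. The case $i=N$ is vacuous. We may assume that $R(v)\subseteq\mathcal V$ for all $v\in\mathcal V$, since this adds no exits.

Call a sequence *bad* if no term is $\preceq$ a later term. If the claim fails, choose a bad sequence $v_1,v_2,\dots$ in $\mathcal V$, successively minimizing the size of the subtree below each term.

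The set $\mathcal W=\bigcup_n(R(v_n)\setminus\{v_n\})$ is wqo. Otherwise take a bad sequence $w_j\in R(v_{n_j})\setminus\{v_{n_j}\}$, and discard an initial segment so that $n_1$ is the least of the $n_j$. Then $v_1,\dots,v_{n_1-1},w_1,w_2,\dots$ is bad, contradicting minimality.

The children of the $v_n$ are of three kinds. Those of level $i-1$ are exits. Those of level $i$ lie in $\mathcal W$. Those of level $i+1$ have all their exits in $\mathcal W$, so they are wqo by induction. Hence the set of all these children is wqo.

Pass to a subsequence of constant signature. If it consists of leaves, it is not bad because $\Lambda$ is wqo. Otherwise, since finite products of wqos are wqo, there are $n<n'$ such that each child of $v_n$ is $\preceq$ the corresponding child of $v_{n'}$. Lemma 6.1 gives $v_n\preceq v_{n'}$. This contradiction proves the claim.

Roots have no exits, so they are wqo. An embedding between roots is the restriction of an element of $G$, which gives (5). ∎

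## 7. When monadic NIP fails

Assume that $T$ is not monadically NIP. We show that (3) and (4) fail. Every finite subset of $\mathfrak M$ has an elementary image in $S$, so we may work in $\mathfrak M$.

### 7.1 Arrays and growth

An *array* consists of a finite set $K$ of *constants*, finitely many *unary families* $(d^\alpha(s))_{s\in\mathbb Q}$, and one *binary family* $(c(s,t))_{s<t}$. We require its members to be pairwise distinct elements, and $\operatorname{Aut}(\mathbb Q,<)$, acting on indices, to act by elementary maps.

The *support* of a tuple is the set of its rational indices. A *copy* is an image under $\operatorname{Aut}(\mathbb Q,<)$. Write $\bar x<\bar y$ if the support of $\bar x$ lies entirely below that of $\bar y$. Let $[E]$ be the set of nonconstant members supported in $E\subseteq\mathbb Q$.

An array is *wild* if it has a *witness*: a member $c=c(s,t)$, a number $z\in(s,t)$, tuples $\bar u,\bar u'$ that are copies of each other supported below $z$, and tuples $\bar v,\bar v'$ that are copies of each other supported above $z$, such that
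$$\bar u c\bar v\not\equiv\bar u'c\bar v,\qquad
\bar u c\bar v\not\equiv\bar u c\bar v'.\tag{7.1}$$

Wild arrays exist. By Ramsey's theorem and compactness, we may assume that $\operatorname{Aut}(\mathbb Q,<)$ acts elementarily on the system in Fact 2.1. Treat constant coordinates of $\bar d_s$ as constants and delete repeated coordinates. The element $c(s,t)$ cannot equal another member, since it would then be independent of $s$ or of $t$, contradicting (7.1).

**Fix a wild array with as few unary families as possible and, subject to that, as few constants as possible.**

**Lemma 7.1.** For each $\mu$ there are a set $D$ of $O(\mu)$ members and $\binom\mu2$ nonconstant members with distinct types over $D$.

*Proof.* Take intervals $L_1<R_1<\cdots<L_\mu<R_\mu$. Copy $(\bar u,\bar u',s)$ into each $L_i$, and $(t,\bar v,\bar v')$ into each $R_j$. Let $D$ consist of the entries of the copied tuples.

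For $i<j$, the member $c(s_i,t_j)$ satisfies (7.1) with the tuples in $L_i$ and $R_j$. If we replace it by $c(s_{i'},t_{j'})$, the first inequivalence fails when $i'\ne i$, and the second fails when $j'\ne j$. ∎

Take $\mu=\lfloor n/\log n\rfloor$, and let $\Omega$ be the set of these $\binom\mu2$ members that lie outside $D$. The number of sets $D\cup X$ with $X\subseteq\Omega$ and $|X|=n-|D|$ is at least
$$(|\Omega|/n)^{n-|D|}=n^{(1-o(1))n}.$$
Given an elementary bijection $D\cup X\to D\cup X_0$, its restriction to $D$ determines the types over $D$ of the elements of $X$, and hence determines $X$. So each orbit accounts for at most $n^{|D|}=e^{O(n)}$ of these sets. Therefore $\pi_G(n)\ge n^{(1-o(1))n}$, and (3) fails.

### 7.2 A link that cannot be broken

For tuples of nonconstant members, write $\bar x\approx\bar y$ if $\bar a\bar x\bar b\equiv\bar a\bar y\bar b$ for all tuples of members with $\bar a<\bar x\bar y<\bar b$. Here $\bar a$ and $\bar b$ may contain constants. This is an equivalence relation, because $\bar a$ and $\bar b$ can be moved arbitrarily far outward. Copies are equivalent.

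Let $\bar x\otimes\bar y$ denote a copy of $\bar x$ placed entirely to the left of a copy of $\bar y$. This operation is well defined and associative on $\approx$-classes, and is compatible with taking subtuples. When we compare reordered products, entries are always matched with their own copies.

A *split* of a finite set $F$ of nonconstant members is a subset $L$ with $F\approx L\otimes(F\setminus L)$. Splits restrict to splits of subsets. They are also closed under intersection and union. Indeed, for splits $L,L'$ with complements $R,R'$,
$$F\approx(L\cap L')\otimes(L\cap R')\otimes(R\cap L')\otimes(R\cap R').$$

**Lemma 7.2.** There are a finite set $F$ of nonconstant members and copies $x<x'$ of one member, both in $F$, such that every split of $F$ containing $x$ contains $x'$.

*Proof.* Write $x\to y$ if, for some finite set containing both, every split containing $x$ contains $y$. The same then holds for every larger finite set. So $\to$ is transitive, and it is invariant under $\operatorname{Aut}(\mathbb Q,<)$.

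Let $F$ consist of the nonconstant entries of a witness. Let $F_0$ and $F_1$ be those in $\bar u\bar u'$ and $\bar v\bar v'$ respectively. No split contains $F_0$ and misses $F_1$: it would contradict the second part of (7.1) if it contained $c$, and the first part otherwise. By closure under intersection and union, there are $x\in F_0$ and $y\in F_1$ such that every split of $F$ containing $x$ contains $y$. Thus $x<y$ and $x\to y$.

We show that $y\to x$ too. A maximal chain of splits gives $F\approx E_1\otimes\cdots\otimes E_m$, where no $E_i$ has a nontrivial split. So $\to$ holds between any two members of one $E_i$.

Join $E_i$ and $E_j$ by an edge if $E_i\otimes E_j\not\approx E_j\otimes E_i$. The union of a connected component is a split, since its factors can be commuted to the left. Hence a path joins the factor containing $x$ to the factor containing $y$. If these factors coincide, then $y\to x$.

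Otherwise, place copies of the factors along this path from left to right. In the union of two consecutive copies, the only nontrivial split is the left copy. So each member of the right copy has an arrow to each member of the left copy. Transitivity and invariance give $y\to x$.

Finally choose a copy $x'$ of $x$ with $x<x'<y$. Invariance gives $y\to x'$, so $x\to x'$. ∎

Fix $F,x,x'$ as in the lemma. Let $q$ be the size of the support of $F$, and put $W=6q$.

There are finitely many pairs of $|F|$-tuples up to copying, and each failure of $\approx$ involves finitely many members. So there is $p$ with the following property:

> **(T)** If two $|F|$-tuples of nonconstant members are supported strictly between $p$-element sets $T^-<T^+$, and have the same type over $K\cup[T^-]\cup[T^+]$, then they are $\approx$-equivalent.

### 7.3 Failure of (4)

Let $H$ be sufficiently large in terms of the array, $p$ and $q$. Put
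$$D^-=\{-H,\dots,0\},\qquad D^+=\{1,\dots,H+1\},\qquad
P_n=D^-\cup\{j/n:0<j<n\}\cup D^+.$$
Call a member of $[P_n]$ *short* if its support spans at most $W$ steps of the ordered set $P_n$. Let
$$B=K\cup[D^-]\cup[D^+],\qquad A_n=B\cup\{\text{short members of }[P_n]\}.$$
Every member of $A_n\setminus B$ is nonconstant and supported in $(-W,W+1)$.

Suppose (4) holds. Then finite sets are wqo, so there are $n_1<n_2<\cdots$ and elementary maps $f_{ij}:A_{n_i}\to A_{n_j}$ with $f_{jl}f_{ij}=f_{il}$.

**Step 1: choosing an embedding.** By Ramsey's theorem, assume that all $f_{ij}$ induce the same partial map from $B$ to $B$. If it sends $b$ to $b'$, then $f_{jl}(b')=f_{il}(b)=b'=f_{jl}(b)$, so $b=b'$. Thus it is the identity on some $B_0\subseteq B$.

For $a\in A_{n_1}\setminus B_0$, injectivity gives $f_{1j}(a)\notin B_0$. Also, $f_{1j}(a)$ cannot equal the same $b\in B\setminus B_0$ for two values of $j$, since a connecting map would then fix $b$.

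Taking $j$ large, we obtain an elementary map $f:A_n\to A_m$ with $m>W|A_n|$ such that **every element is either fixed or sent outside $B$**.

**Step 2: the embedding fixes both ends.** Mark every $q$th point of $P_n$. By Ramsey's theorem and the choice of $H$, there is a large set $E$ of marked points in $[-H,-W]$ such that, in each family, $f$ fixes either all or none of the members in $[E]$. Call each family and each constant *fixed* or *moved* accordingly. We claim that none is moved.

Let $\bar a,\bar a'$ be copies of each other consisting of members of the fixed kind. Let $\bar b,\bar b'$ be copies of each other consisting of members of the moved kind. If their lengths are at most that of a witness, then
$$\bar a\bar b\equiv\bar a'\bar b'.\tag{7.2}$$
To see this, use copying to arrange that $\bar b'=\bar b$ and that everything is supported in $E$. Then $f\bar b$ lies to the right of $E$, so $\bar a\bar b\equiv\bar a\,f\bar b\equiv\bar a'f\bar b\equiv\bar a'\bar b$.

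There are three cases to exclude.

*Some unary family is of the opposite kind to the binary family.* Collect the entries of $\bar u\bar v$ of that opposite kind, and take a copy $\bar e$ of them to the right of the witness. By (7.2), we may substitute $\bar e$ for the corresponding entries in each of the three tuples in (7.1). Keep only the families of the same kind as $c$, restrict them to an interval that contains the witness and lies left of $\bar e$, and add $\bar e$ to the constants. This is a wild array with fewer unary families, a contradiction.

*All families are moved.* Copy the configuration of Lemma 7.1 into $E$ and apply $f$. We obtain $\binom\mu2$ short members of $[P_m]$ with distinct types over $f(D)$. But the type of a short member over $f(D)$ is determined by its family and the position of its support relative to the support of $f(D)$. There are only $O(W\mu)$ possibilities. This is a contradiction for a large $\mu$ independent of $n$ and $m$.

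*All families are fixed, but some constant is moved.* Let $\bar e$ list the moved constants, and take a witness supported in $E$. Delete these constants from its tuples and append $f\bar e$ to both $\bar v$ and $\bar v'$. The tuple $f\bar e$ consists of nonconstant members to the right of $E$, and $f$ fixes the remaining entries. So (7.1) still holds. The array without $\bar e$ is therefore wild, again a contradiction.

This proves the claim. Arguing symmetrically on the right, we obtain sets of marked points
$$E^-\subseteq[-H,-W],\qquad E^+\subseteq[W+1,H+1],$$
each of size $p+2$, such that $f$ fixes $K\cup[E^-]\cup[E^+]$. Let $T^-$ be the first $p$ points of $E^-$ and $T^+$ the last $p$ points of $E^+$.

**Step 3: linking the ends.** Let $x_0$ be the copy of $x$ on the last one or two points of $E^-$. Extend it to a sequence of copies $x_0<x_1<\cdots<x_h$, with $x_h$ on the first one or two points of $E^+$. Place each intermediate copy on one mark or two consecutive marks, leaving at most one unused mark between successive copies.

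Since marks are $q$ steps apart, there is a copy $F_i\subseteq[P_n]$ of $F$ taking $(x,x')$ to $(x_i,x_{i+1})$ and extending fewer than $q$ steps beyond them. The first of these copies lies in $[D^-]$ and the last in $[D^+]$. The others span at most $6q=W$ steps. Thus every $F_i$ lies in $A_n$, and is supported strictly between $T^-$ and $T^+$.

By Step 1, $f(F_i)$ also consists of nonconstant members supported strictly between $T^-$ and $T^+$. So (T) gives $f(F_i)\approx F_i$. Hence every split of $f(F_i)$ containing $f(x_i)$ contains $f(x_{i+1})$.

Each member of $A_m$ spans at most $W$ of the $m$ gaps of $P_m$ inside $[0,1]$. Since $m>W|A_n|$, there is $z\in(0,1)$ such that every nonconstant member of $f(A_n)$ is supported entirely on one side of $z$. The members to the left of $z$ form a split of each $f(F_i)$.

Now $f(x_0)=x_0$ lies to the left of $z$. By induction, so does every $f(x_i)$. But $f(x_h)=x_h$ lies to the right of $z$. This contradiction shows that (4) fails, and completes the proof of the Theorem. ∎
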